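\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\me}{\mathrm e}
\newcommand{\mi}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\G}{\mathbb G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[A sharp transition for ground states and fronts]{A sharp phase transition for ground states and Fisher-KPP fronts in quasi-periodic media}
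\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linearization $\Delta+c$ of the Fisher-KPP equation at the top of its spectrum. Let $c=c_0+\kappa V$, where $V$ is a trigonometric polynomial with nonnegative Fourier coefficients, with one frequency on $\Z$ or two frequencies on $\R$. The main example is $\cos2\pi x+\cos2\pi\alpha x$. For every irrational $\alpha$ we prove that there is exactly one critical coupling $\kappa_c$. The Lyapunov exponent at the top of the spectrum vanishes up to $\kappa_c$ and leaves zero linearly, so fronts of arbitrarily large speed exist if and only if $\kappa\le\kappa_c$. For Diophantine $\alpha$, the ground state is quasi-periodic below $\kappa_c$ and exponentially localized above it. The main tool is a correlation inequality, valid in any dimension. It also gives almost periodic planar fronts in every direction, for instance for the almost Mathieu medium on $\Z^d$ with $|\kappa|<1$.
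\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background and main results}
Consider the Fisher-KPP equation
\begin{equation}\label{kpp}
u_t=\Delta u+c(x)u(1-u),\qquad x\in\X,
\end{equation}
where $\X=\Z^d$ or $\R^d$, $\Delta=\Delta_1+\dots+\Delta_d$ is the discrete or the usual Laplacian, and $c$ is almost periodic with $\inf c>0$. In periodic media there are fronts in every direction and with every speed above a minimal one \cite{BH02,W}.

For $d=1$, the almost periodic problem was treated by Nadin and Rossi \cite{NR} on $\R$ and by Liang, Wang, Zhou and Zhou \cite{LWZZ} on $\Z$. Let $\lambda_1$ be the maximum of the spectrum of $\cL=\Delta+c$, let $L(E)$ be the Lyapunov exponent, and put
\[
\underline L=L(\lambda_1),\qquad w^*=\inf_{E>\lambda_1}\frac E{L(E)},\qquad \underline w=\frac{\lambda_1}{\underline L}\in(0,\infty].
\]
These papers construct generalized transition fronts, in the sense of \cite{BH12}, with every average speed in $[w^*,\underline w)$, and exclude speeds below $w^*$. Liang, Xu, Zhou and Zhou \cite{LXZZ} recently excluded speeds above $\underline w$. So the speeds fill a half-line, as in a periodic medium, exactly when $\underline L=0$. This is the case if $\cL\phi=\lambda_1\phi$ has a positive almost periodic solution, which we call an \emph{almost periodic ground state}.

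What remains is to decide which media have these properties. Take the example discussed in \cite{NR},
\begin{equation}\label{bichro}
c(x)=c_0+\kappa(\cos2\pi x+\cos2\pi\alpha x),\qquad x\in\R .
\end{equation}
For Diophantine $\alpha$, KAM theory applies at small $\kappa$ \cite{Ko,E}, while at large $\kappa$ one has positive exponents and localization \cite{FSW,SS,Bj}. Numerical work indicates a single critical coupling in between \cite{YKBS}. Sharp transitions have been proved for the almost Mathieu operator \cite{J} and for other models whose Lyapunov exponent can be computed \cite{WXYZZ}, and there are asymptotic results in the adiabatic limit \cite{FK}. For \eqref{bichro}, to our knowledge, neither repeated transitions nor a whole interval of critical couplings had been excluded. The paper \cite{LWZZ} asks whether smallness and arithmetic conditions can be removed, and notes that the continuous case is largely open. The paper \cite{NR} asks what happens in higher dimensions.

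We describe a medium by a compact metrizable abelian group $\Omega$, a continuous homomorphism $\iota:\X\to\Omega$ with dense image, and a real function $c\in C(\Omega)$. The coefficient in \eqref{kpp} is then $c_\theta(x)=c(\theta+\iota x)$, $\theta\in\Omega$. Neither $\lambda_1$ nor $L$ depends on $\theta$. Our first theorem concerns the following two cases, where $\T=\R/\Z$, $\alpha$ is irrational and $\Omega=\T^m$:
\[
\text{(Z)}\quad \X=\Z,\ m=1,\ \iota x=\alpha x;\qquad\quad
\text{(R)}\quad \X=\R,\ m=2,\ \iota x=(x,\alpha x).
\]
We call $\alpha$ Diophantine if $\operatorname{dist}(n\alpha,\Z)\ge\gamma n^{-\tau}$ for some $\gamma,\tau>0$ and all $n\ge1$.

\begin{Theorem}\label{main1}
In case {\rm(Z)} or {\rm(R)}, let $V$ be a real trigonometric polynomial on $\T^m$ of mean zero, such that $\hat V\ge0$ and the support of $\hat V$ generates $\Z^m$. Let $c=c_0+\kappa V$ with $\kappa\ge0$. There is $\kappa_c\in(0,\infty)$ with the following properties.
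\begin{enumerate}
\item $\underline L(\kappa)$ is nondecreasing and vanishes if and only if $\kappa\le\kappa_c$. The limit $\lim_{\kappa\searrow\kappa_c}\underline L(\kappa)/(\kappa-\kappa_c)$ exists and lies in $(0,\infty)$.
\item In the sense of Avila (see Section \ref{cocycles}), the energy $\lambda_1$ is subcritical for $\kappa<\kappa_c$, critical for $\kappa=\kappa_c$, and supercritical for $\kappa>\kappa_c$.
\item Let $\alpha$ be Diophantine. For $\kappa<\kappa_c$ there is a ground state $\phi(\theta+\iota x)$ with $\phi\in C(\T^m)$ positive. For $\kappa>\kappa_c$ and $\theta=0$, $\lambda_1$ is an eigenvalue with a positive, exponentially decaying eigenfunction.
\end{enumerate}
\end{Theorem}

The proof rests on a comparison principle that needs neither smoothness nor arithmetic conditions.

\begin{Definition}
A real function $c^\sharp\in C(\Omega)$ is a \emph{majorant} of $c$ if $|\hat c(\chi)|\le\hat c^\sharp(\chi)$ for every nontrivial character $\chi$ of $\Omega$.
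\end{Definition}

For $I\subset\{1,\dots,d\}$, let $\X_I$ be the corresponding coordinate subgroup of $\X$ and let $\Delta_I=\sum_{i\in I}\Delta_i$.

\begin{Theorem}\label{main2}
Let $c^\sharp$ be a majorant of $c$.
\begin{enumerate}
\item If $d=1$, then $L_c(\lambda_1(c)+s)\le L_{c^\sharp}(\lambda_1(c^\sharp)+s)$ for all $s\ge0$.
\item Let $d\ge1$. Suppose that, for some $I$ and $\theta$, the image $\iota(\X_I)$ is dense and the operator $\Delta_I+c^\sharp_\theta$ on $\X_I$ has an eigenfunction lying between two positive constants. Then for every $p\in\R^d$ there are $\Lambda(p)\in\R$ and a positive $\phi_p\in C(\Omega)$ such that, for all $\theta$,
\[
(\Delta+c_\theta)\big(\me^{-p\cdot x}\phi_p(\theta+\iota x)\big)=\Lambda(p)\,\me^{-p\cdot x}\phi_p(\theta+\iota x)\quad\text{on }\X.
\]
Moreover, $\max\phi_p/\min\phi_p$ is bounded uniformly in $p$.
\end{enumerate}
\end{Theorem}

Thus one ground state of the majorant, even in a single coordinate direction, gives all the exponential solutions needed to construct fronts.

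\begin{Definition}
An \emph{almost periodic planar front} with unit direction $e$ and speed $w$ is a continuous $U:\R\times\Omega\to(0,1)$ such that $U(-\infty,\theta)=1$ and $U(+\infty,\theta)=0$ uniformly in $\theta$, and such that $U(z+x\cdot e-wt,\theta+\iota x)$ solves \eqref{kpp} with coefficient $c_\theta$ for every $(z,\theta)$.
\end{Definition}

\begin{Theorem}\label{main3}
Assume the hypothesis of Theorem \ref{main2}(2) and $\min c>0$. For a unit vector $e$, put $w^*(e)=\min_{\mu>0}\Lambda(\mu e)/\mu$.
\begin{enumerate}
\item For every $w>w^*(e)$ there is a time-increasing almost periodic planar front with direction $e$ and speed $w$.
\item There is no almost periodic planar front with direction $e$ and speed $w<w^*(e)$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
For any number of frequencies and any continuous $V$ with $\hat V\ge0$, Theorem \ref{main2} shows that the couplings with an almost periodic ground state form an interval. When $d=1$, so do the couplings with $\underline L=0$. We prove that the endpoints coincide only in the setting of Theorem \ref{main1}(3). We do not describe the ground state at $\kappa_c$, nor planar fronts with speed exactly $w^*(e)$.
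\end{Remark}

\subsection{Applications}
The first application covers \eqref{bichro} for every irrational $\alpha$.

\begin{Corollary}\label{cor1}
In the setting of Theorem \ref{main1}, assume $\min c>0$.
\begin{enumerate}
\item If $\kappa\le\kappa_c$, then \eqref{kpp} has generalized transition fronts with every average speed $w\ge w^*$.
\item If $\kappa>\kappa_c$, their average speeds are bounded. For fixed $c_0>-\kappa_c\min V$, the supremum of the speeds is asymptotic to $C/(\kappa-\kappa_c)$ as $\kappa\searrow\kappa_c$, for some $C>0$.
\end{enumerate}
\end{Corollary}

In higher dimensions we need an arithmetic condition along one axis only.

\begin{Corollary}\label{cor2}
The conclusions of Theorem \ref{main3} hold for the following positive media.
\begin{enumerate}
\item $c_\theta(n)=c_0+2\kappa\cos2\pi(\theta+n\cdot\alpha)$ on $\Z^d$, where $|\kappa|<1$, $\alpha_1$ is Diophantine and $\alpha_2,\dots,\alpha_d$ are arbitrary. The bound $1$ cannot be increased.
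\item $c\in C(\T^m)$ with $\sum_{k\ne0}|k|^r|\hat c(k)|<\epsilon$, on $\Z^d$ or $\R^d$, where the frequency vector of the first axis is Diophantine and $r,\epsilon$ depend only on that vector.
\end{enumerate}
\end{Corollary}

We now describe the ideas and their sources. Theorem \ref{main2} comes from passing to sum and difference variables in two copies of the system. This is Ginibre's method for plane rotators \cite{G}, with phases handled as in \cite{MMP}; see also \cite{FP}. Miyao \cite{M} proved Griffiths inequalities of this kind for Schr\"odinger operators with square integrable ground states, and inequality \eqref{minor} below has the form of the inequality for lattice Gaussians in \cite{RS}.

Monotonicity alone does not exclude a critical interval. For that we also use the width $h(E)$ of the strip in which the Green function is analytic in $\theta$. When $\kappa$ grows, the correlation inequality pushes $L$ up and $h$ down, the latter by a definite amount. We show that near a critical point $L-h$ is analytic in $(E,\kappa)$, whereas $L$ has infinite slope at $\lambda_1$. These facts force $L-h$ to cross zero transversally.

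The analyticity holds because the acceleration at $\lambda_1$ is at most one, which we derive from a Liouville theorem for the dual operator. The link between acceleration and the dual operator, and the role of acceleration one, were developed for lattice operators in \cite{GJYZ,GJY}. The proof of localization adapts Jitomirskaya's interpolation argument \cite{J}; compare \cite{HS}.

\subsection{Structure of the paper}
Section 2 lists the known results that we use. Section 3 proves the correlation inequality and Theorem \ref{main2}. Section 4 proves Theorem \ref{main3}. Section 5 proves Theorem \ref{main1} and the corollaries.

\section{Preliminaries}
We write $\la f\ra$ for the Haar mean of $f$. A bounded function on $\Omega$ with nonnegative Fourier coefficients has an absolutely convergent Fourier series, by Fej\'er summation. Hence the same is true of a majorant and of every function that it majorizes. On $\R^d$, solutions are understood in the mild sense. They are classical if $c_\theta$ is H\"older continuous.

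\subsection{Heat kernel and Green function}
Let $d=1$. Let $P^c_t(x;\theta)$ be the kernel of $\me^{t(\Delta+c_\theta)}$ between $x$ and $0$, and for $E>\lambda_1$ let
\[
G^c_E(x;\theta)=\int_0^\infty\me^{-Et}P^c_t(x;\theta)\,dt .
\]
For each $\epsilon>0$, uniformly in $t>0$ and $\theta$,
\begin{equation}\label{diag}
C_\epsilon^{-1}\me^{(\lambda_1-\epsilon)t}\le P^c_t(0;\theta)/P^0_t(0)\le C_\epsilon\me^{(\lambda_1+\epsilon)t}.
\end{equation}
For bounded $t$ this follows from the Feynman--Kac formula. For large $t$ the upper bound follows from the spectral theorem. The lower bound follows by comparison with the Dirichlet problem on $[-R,R]$, whose principal eigenvalue tends to $\lambda_1$ uniformly in $\theta$.

We use three more standard facts; see \cite{NR,LWZZ} and \cite[Section 2.1]{LXZZ}. For $E\ge\lambda_1$, a nonzero real solution of $\cL u=Eu$ has at most one zero or change of sign. By the Thouless formula, $L$ is continuous and concave on $[\lambda_1,\infty)$. Finally,
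\begin{equation}\label{decay}
\lim_{x\to\pm\infty}|x|^{-1}\log G_E^c(x;\theta)=-L(E)<0,\qquad E>\lambda_1 .
\end{equation}

\subsection{One-frequency cocycles}\label{cocycles}
Let $c=\kappa V$ as in Theorem \ref{main1}, and $E\in\R$. In case (R) we identify $\theta\in\T$ with $(0,\theta)\in\Omega$. Let $A(\theta)$ be the transfer matrix of $\cL u=Eu$ from $x=0$ to $x=1$. It acts on $(u(x),u(x-1))$ in case (Z) and on $(u(x),u'(x))$ in case (R), and it is entire in $\theta$. Put $A_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta)$.

The \emph{height} of a complex $\theta$ is $2\pi\operatorname{Im}\theta$. Let $L(E,y)$ be the Lyapunov exponent of the cocycle $(\alpha,A)$ on the circle at height $y$. The \emph{acceleration} is the right derivative of $L(E,\cdot)$ at $0$. An energy in the spectrum is \emph{supercritical} if $L(E)>0$. If $L(E)=0$, it is \emph{critical} when the acceleration is positive and \emph{subcritical} otherwise.

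\begin{Theorem}\label{known}
Let $\alpha$ be irrational.
\begin{enumerate}
\item {\rm\cite{BJ,AJS}} The Lyapunov exponent is continuous on the space of analytic $2\times2$ matrix functions, including noninvertible ones.
\item {\rm\cite{A15}} $L(E,\cdot)$ is even, convex and piecewise affine with integer slopes. The acceleration is upper semicontinuous in $(E,\kappa)$.
\item {\rm\cite{A15}} The cocycle is uniformly hyperbolic at height $y$ if and only if $L(E,\cdot)$ is positive and affine near $y$. In that case the invariant directions are holomorphic in $\theta$, $L(E,y)$ is real analytic in $(E,\kappa)$, and the slope is minus the winding number of the multiplier on the unstable direction. Uniform hyperbolicity and this winding number persist under small changes of $\alpha$ and $A$.
\item {\rm\cite{Jo}} $E$ lies outside the spectrum if and only if the cocycle is uniformly hyperbolic at height $0$.
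\item {\rm\cite{F}} At each height $y$, $\|A_N(\theta)\|\le\me^{NL(E,y)+o(N)}$ uniformly in $\theta$.
\end{enumerate}
\end{Theorem}

The next statement combines Avila's almost reducibility theorem \cite{A23} with Eliasson's theorem \cite{E,HA}. It is needed only for the first assertion of Theorem \ref{main1}(3) and its use in Corollary \ref{cor2}(1).

\begin{Theorem}\label{reduce}
If $\alpha$ is Diophantine, $E$ is subcritical and the fibered rotation number is zero, then $B(\theta+\alpha)^{-1}A(\theta)B(\theta)$ is constant for some analytic $B:\R/2\Z\to\mathrm{SL}(2,\R)$.
\end{Theorem}

\section{Properties of the linearized problem}
\subsection{A correlation inequality}
Let $\G$ be one of two groups. The first is $\Omega$, on which $x\in\X$ acts by adding $\iota x$. The second is $\X\times\Omega$, on which $\X$ acts in the first factor, and on which we regard $c$ as the function $c(\theta+\iota x)$. In both cases we write the action as $z\mapsto z+x$, and $\Delta_i$ acts along orbits.

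\begin{Definition}
For bounded continuous real functions $f,g$ on $\G$, we write $f\prec g$ if, for every $z\in\G$, the kernel
\[
K_z(a,b)=f(z+a+b)\,g(a-b),\qquad a,b\in\G,
\]
is symmetric and positive semidefinite.
\end{Definition}

This relation passes to pointwise limits and to subgroups. For fixed $g$, the functions $f\prec g$ form a convex cone. The relation $1\prec g$ says that $g$ is positive definite.

\begin{Lemma}
Let $f\prec g$, where $f,g\ge0$ and $f\not\equiv0$. Then
\begin{equation}\label{minor}
f(z)^2g(y)^2\le f(z+y)f(z-y)g(0)^2 .
\end{equation}
On a compact group, for every character $\chi$,
\begin{equation}\label{fourier}
|\hat f(\chi)|\,\la g\ra\le\la f\ra\,\hat g(\chi).
\end{equation}
\end{Lemma}

\begin{proof}
By symmetry of the kernels, $g$ is even. Inequality \eqref{minor} says that the minor of $K_{z-y}$ on $\{0,y\}$ is nonnegative. For $|\zeta|=1$, put $F_z(a)=\chi(a)+\zeta\overline\chi(z+a)$. Then
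\[
\overline{F_z(a)}F_z(b)=2\operatorname{Re}\chi(a-b)+2\operatorname{Re}\big(\zeta\overline\chi(z+a+b)\big).
\]
Multiply by $K_z(a,b)$ and integrate in $a,b,z$. The variables $z+a+b$ and $a-b$ are independent and uniformly distributed, so $\la f\ra\hat g(\chi)+\operatorname{Re}(\zeta\hat f(\chi))\la g\ra\ge0$. Now minimize over $\zeta$.
\end{proof}

\begin{Proposition}\label{ginibre}
Let $c^\sharp$ be a majorant of $c$, let $p\in\R^d$, and let $\sigma_i\ge\sigma_i^\sharp\ge0$. Put
\[
\cA=\sum_i\sigma_i\,\me^{p\cdot x}\Delta_i\me^{-p\cdot x}+c,\qquad
\cA^\sharp=\sum_i\sigma_i^\sharp\Delta_i+c^\sharp .
\]
If $f\prec g$, then $\me^{t\cA}f\prec\me^{t\cA^\sharp}g$ for all $t\ge0$.
\end{Proposition}

\begin{proof}
By the Feynman--Kac formula, the Trotter products converge pointwise. So it suffices to treat the potentials and each direction $i$ separately. Additive constants in the generators play no role.

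\emph{Potentials.} The kernel $K_z$ is multiplied by $\exp t[c(z+a+b)+c^\sharp(a-b)]$. For a nontrivial character, write $\chi(a)=\me^{\mi A}$, $\chi(b)=\me^{\mi B}$, $\hat c(\chi)\chi(z)=r\me^{2\mi\vartheta}$ and $r^\sharp=\hat c^\sharp(\chi)\ge r\ge0$. The real part of its contribution to the bracket is
\begin{multline*}
r\cos(A+B+2\vartheta)+r^\sharp\cos(A-B)\\
=(r^\sharp+r)\cos(A+\vartheta)\cos(B+\vartheta)+(r^\sharp-r)\sin(A+\vartheta)\sin(B+\vartheta).
\end{multline*}
This is a positive semidefinite kernel. The claim follows from Schur's product theorem and the exponential series.

\emph{Diffusion on $\Z^d$.} Put $r_\pm=\sigma_i\me^{\mp p_i}$ and $r=\sigma_i^\sharp$. Up to a multiple of $K_z$, the kernels evolve by
\begin{multline*}
\partial_tK_z(a,b)=r_+K_{z-e_i}(a+e_i,b+e_i)+r_-K_{z-e_i}(a,b)\\
+rK_{z-e_i}(a+e_i,b)+rK_{z-e_i}(a,b+e_i).
\end{multline*}
The matrix $\left(\begin{smallmatrix}r_+&r\\r&r_-\end{smallmatrix}\right)$ is positive semidefinite, since $r_+r_-\ge r^2$. So the right side is a bounded operator that preserves families of positive semidefinite kernels. The same is then true of its exponential.

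\emph{Diffusion on $\R^d$.} Take independent Gaussian variables $\xi,\xi',\zeta$ along the $i$th axis. Let $\xi,\xi'$ be centered with variance $\sigma_i^\sharp t$, and let $\zeta$ have mean $-2\sigma_ip_it$ and variance $2(\sigma_i-\sigma_i^\sharp)t$. Since $\xi+\xi'$ and $\xi-\xi'$ are independent, the new kernel is a positive multiple of $\mathbb E\,K_{z+\zeta}(a+\xi,b+\xi')$. It is positive semidefinite because $\xi$ and $\xi'$ are independent and have the same law.
\end{proof}

\subsection{Comparison of Lyapunov exponents}
Let $d=1$ and $\G=\X\times\Omega$. Let $g$ be $\delta_0(x)$ on $\Z$, or a centered Gaussian density in $x$ on $\R$. Then $g(z+a+b)g(a-b)$ has the form $F_z(a)F_z(b)$, so $g\prec g$. Apply Proposition \ref{ginibre} with $p=0$, $\sigma=\rho$ and $\sigma^\sharp=1$, and on $\R$ let the Gaussian concentrate at $0$. This gives
\begin{equation}\label{heat}
P^c_{\rho t}\prec P^{c^\sharp}_t\quad\text{whenever $\rho\ge1$ and $c^\sharp$ is a majorant of $\rho c$.}
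\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}(1)]
Take $\rho=1$ and $\theta=0$. By \eqref{minor},
\[
\frac{P^{c^\sharp}_t(x)}{P^{c^\sharp}_t(0)}\le\frac{P^c_t(x)+P^c_t(-x)}{2P^c_t(0)} .
\]
For $s'>s>0$, we use \eqref{diag} and integrate in $t$ to obtain
\[
G^{c^\sharp}_{\lambda_1(c^\sharp)+s'}(x)\le C\big(G^c_{\lambda_1(c)+s}(x)+G^c_{\lambda_1(c)+s}(-x)\big),
\]
with $C$ independent of $x$. The result follows from \eqref{decay} and the continuity of $L$.
\end{proof}

\subsection{Positive exponential solutions}
\begin{proof}[Proof of Theorem \ref{main2}(2)]
Work on $\G=\Omega$, with all $\sigma_i=1$ and $\cA^\sharp=\Delta_I+c^\sharp$. Let $\lambda$ be the eigenvalue in the hypothesis, and put $g_t=\me^{t(\cA^\sharp-\lambda)}1$. Comparison with the eigenfunction gives $M^{-1}\le g_t\le M$ on a dense orbit, hence on $\Omega$, with $M$ independent of $t$.

The operator $\cA^\sharp$ is self-adjoint on $L^2(\Omega)$ and $g_t$ is bounded. By the spectral theorem, $g_t$ converges in $L^2$ to some $g$ with $\cA^\sharp g=\lambda g$ and $M^{-1}\le g\le M$. Proposition \ref{ginibre} with $c=0$ and $p=0$ gives $1\prec g_t$, so $\hat g\ge0$. Hence $\hat g$ is summable, $g$ is continuous, and $1\prec g$.

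The set
\[
\mathcal K=\{f\in C(\Omega):f\ge0,\ \la f\ra=1,\ f\prec g\}
\]
is nonempty, closed and convex. It is compact by \eqref{fourier}. By Proposition \ref{ginibre}, the continuous semiflow $f\mapsto\me^{t\cA}f/\la\me^{t\cA}f\ra$ preserves $\mathcal K$. By Schauder's theorem, the fixed point sets at times $2^{-n}$ are nonempty. They are compact and nested, so the semiflow has a fixed point $\phi_p$. Then $\me^{t\cA}\phi_p=\me^{t\Lambda(p)}\phi_p$ for some $\Lambda(p)$, which is the required equation.

Finally, \eqref{minor} at a maximum point $z$ of $\phi_p$ gives $\min\phi_p\ge M^{-4}\max\phi_p$.
\end{proof}

\section{Construction of the fronts}
Normalize $\max\phi_p=1$. Since $\phi_p$ is bounded away from zero,
\[
\Lambda(p)=\lim_{t\to\infty}t^{-1}\log\big(\me^{t\cL}\me^{-p\cdot x}\big)(0).
\]
So $\Lambda$ is convex and $\Lambda(p)\ge\min c+|p|^2$. Pairing the equation for $\phi_p$ with $\phi_{-p}$ in $L^2(\Omega)$ shows that $\Lambda$ is even.

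\subsection{Existence for $w>w^*(e)$}
For a Borel function $U:\R\times\Omega\to[0,1]$, put $(\Phi_tU)(z,\theta)=u(t,0)$, where $u$ solves \eqref{kpp} with coefficient $c_\theta$ and
\[
u(0,x)=U(z+wt+x\cdot e,\theta+\iota x).
\]
The semiflow $\Phi_t$ preserves order and continuity, commutes with translations in $z$, and passes to pointwise limits. Its fixed points are the profiles of entire solutions $U(z+x\cdot e-wt,\theta+\iota x)$.

By convexity there are $0<\mu<\nu\le2\mu$ with $\Lambda(\mu e)=\mu w$ and $\Lambda(\nu e)<\nu w$. As in the periodic theory, put
\[
\overline U=\min\{1,\me^{-\mu z}\phi_{\mu e}\},\qquad
U_0=\max\{0,\me^{-\mu z}\phi_{\mu e}-A\me^{-\nu z}\phi_{\nu e}\}.
\]
Then $\overline U$ is a supersolution. If $A$ is large, then wherever $U_0>0$ we have $z>0$ and
\[
A(\nu w-\Lambda(\nu e))\me^{-\nu z}\phi_{\nu e}\ge c\,\me^{-2\mu z}\ge cU_0^2 .
\]
So $U_0\le\overline U$ is a subsolution, and so is $\underline U(z,\theta)=\sup_{z'\ge z}U_0(z',\theta)\le\overline U$.

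As $t\to\infty$, $\Phi_t\overline U$ decreases to an upper semicontinuous fixed point $U^+$, and $\Phi_t\underline U$ increases to a lower semicontinuous fixed point $U^-\le U^+$. Both are nonincreasing in $z$. The function $U^-$ is bounded away from zero on each set $\{z\le z_0\}$, and $U^+/U^-\to1$ uniformly as $z\to+\infty$. Hence $\gamma=\sup U^+/U^-$ is finite.

Suppose $\gamma>1$. Along a maximizing sequence $(z_n,\theta_n)$, the $z_n$ are bounded above. A subsequence of the corresponding entire solutions converges locally uniformly to solutions $u^\pm$ with a common coefficient $c_\theta$. They satisfy $u^-(0,0)>0$, $v:=\gamma u^--u^+\ge0$ and $v(0,0)=0$. For large $M$,
\[
v_t-\Delta v+Mv\ge c_\theta\gamma(\gamma-1)(u^-)^2 .
\]
Duhamel's formula then gives $v(0,0)>0$, a contradiction.

So $U=U^+=U^-$ is continuous, and it tends to $0$ uniformly as $z\to+\infty$. Its limit as $z\to-\infty$ is a fixed point bounded away from zero. Comparison with $y'=(\min c)y(1-y)$ shows that this limit is $1$, and the convergence is uniform by Dini's theorem. The strong maximum principle gives $U<1$ and strict monotonicity in $z$. This proves Theorem \ref{main3}(1).

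\subsection{Non-existence for $w<w^*(e)$}
In this case $a=\inf_{\mu\ge0}(\Lambda(\mu e)-\mu w)$ is positive. Suppose that $U$ is a front, and choose $z_1$ with $cU\le a/4$ for $z\ge z_1$. On $\R\times\Omega$ we have
\[
w\partial_zU+\Delta U+cU=cU^2
\]
weakly. Here $\Delta$ acts along the orbits $(z+x\cdot e,\theta+\iota x)$ and is symmetric for $dz\,d\theta$. For $\mu>0$, let
\[
\Psi=(1+\me^{\delta(z-R)})^{-1}\me^{\mu z}\phi_{-\mu e}(\theta).
\]
If $\delta>0$ is small, locally uniformly in $\mu\ge0$ and uniformly in $R$, then $(\Delta+c-w\partial_z)\Psi\ge\frac34a\Psi$.

Assume that $\int_{z>0}\me^{(\mu-\delta)z}U<\infty$. Testing the equation with $\Psi$ gives $\frac a2\int\Psi U\le(\max c)\int_{z\le z_1}\Psi$. Letting $R\to\infty$, we obtain
\begin{equation}\label{laplace}
\int\me^{\mu z}U\,dz\,d\theta\le C\mu^{-1}\me^{\mu z_1},
\end{equation}
where $C$ is independent of $\mu$, by the uniform lower bound on $\phi_p$. The assumption holds for $\mu<\delta$, so by iteration \eqref{laplace} holds for every $\mu>0$. Letting $\mu\to\infty$ gives $U=0$ for $z>z_1$. This contradiction proves Theorem \ref{main3}(2).

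\section{Positive solutions at the top of the spectrum}
Until Section \ref{apps} we work in the setting of Theorem \ref{main1}. Since $c_0$ only shifts the energy, we take $c_0=0$. The function $\lambda_1(\kappa)$ is convex and Lipschitz.

\subsection{The width of analyticity}
Put $h(E)=\sup\{y\ge0:L(E,y)=L(E)\}$.

\begin{Lemma}\label{width}
For $E>\lambda_1$, let $\hat G_E(k)$ be the Fourier coefficients of $\theta\mapsto G_E(0;\theta)$ on $\T$. Then
\[
h(E)=\liminf_{|k|\to\infty}\,-|k|^{-1}\log|\hat G_E(k)| .
\]
\end{Lemma}

\begin{proof}
Let $\Pi(\theta)$ be the projection onto the stable direction along the unstable one. Then
\begin{equation}\label{proj}
\Pi(\theta+\alpha)A(\theta)=A(\theta)\Pi(\theta),\qquad G_E(0;\theta)=\pm\Pi_{12}(\theta),
\end{equation}
the second identity being the Wronskian formula for the Green function. By Theorem \ref{known}(3), $\Pi$ is holomorphic at heights $|y|<h(E)$, and hence so is $G_E(0;\cdot)$.

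Conversely, suppose that $G_E(0;\cdot)$ is holomorphic on the annulus $S$ of heights $|y|<h'$. Put $v_n=A_n(\theta)^{-1}(0,1)^T$. By \eqref{proj},
\[
\det(\Pi(\theta)v_n,v_n)=\pm G_E(0;\theta+n\alpha),\qquad n=0,1,2 .
\]
For real $\theta$ these three vectors are pairwise independent, because no nonzero solution vanishes twice. So the three equations determine the quadratic form $\det(\Pi v,v)$. Together with $\operatorname{tr}\Pi=1$, they determine $\Pi$. By Cramer's rule, $\Pi$ extends meromorphically to $S$. By \eqref{proj} its poles form a discrete set invariant under an irrational rotation, so there are none.

The range and the kernel of $\Pi$ are holomorphic line bundles on an annulus, hence trivial. So $A$ is holomorphically conjugate on $S$ to $\operatorname{diag}(\mathfrak m,\mathfrak m^{-1})$. The mean of $\log|\mathfrak m|$ at height $y$ is affine in $y$, and its absolute value is $L(E,y)$. It is constant near $y=0$, hence for $|y|<h'$. Thus $h(E)\ge h'$.
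\end{proof}

Write $L_\kappa(s)$ and $h_\kappa(s)$ for the values of $L$ and $h$ at coupling $\kappa$ and energy $\lambda_1(\kappa)+s$.

\begin{Lemma}\label{mono}
Let $0<\kappa_0<\kappa$, $s>0$ and $s'>s\kappa_0/\kappa$. Then
\[
L_\kappa(s)\ge L_{\kappa_0}(s)\ge L_0(s),\qquad h_\kappa(s)\le h_{\kappa_0}(s').
\]
\end{Lemma}

\begin{proof}
The inequalities for $L$ follow from Theorem \ref{main2}(1). Use \eqref{heat} with $\rho=\kappa/\kappa_0$, restricted to the subgroup $\{x=0\}\times\T$. By \eqref{fourier} and \eqref{diag},
\[
\me^{-\lambda_1(\kappa_0)\rho t}\,|\hat P^{\kappa_0V}_{\rho t}(k)|\le C_\epsilon\me^{\epsilon t}\,\me^{-\lambda_1(\kappa)t}\hat P^{\kappa V}_t(k).
\]
Take $\epsilon=\rho s'-s$, multiply by $\me^{-\rho s't}$, integrate in $t$, and apply Lemma \ref{width}.
\end{proof}

\subsection{The acceleration is at most one}
Fix $\kappa>0$ and put $v=\kappa\hat V$. For $\beta,\xi\in\R$ and $k\in\Z^m$, define
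\[
\begin{array}{lll}
\text{(Z)}&\omega(k)=\beta k,&Q(k)=2-2\cos2\pi(\xi+\omega(k)),\\[2pt]
\text{(R)}&\omega(k)=k_1+\beta k_2,&Q(k)=4\pi^2(\xi+\omega(k))^2 .
\end{array}
\]
The dual of $E-\cL$ at frequency $\beta$ is the operator
\[
(T\psi)(k)=(E+Q(k))\psi(k)-\sum_lv(k-l)\psi(l).
\]

\begin{Lemma}\label{liouville}
For every $B>0$ there is $\delta=\delta(v,B)>0$ with the following property. Suppose that $|E|,|\beta|\le B$ and that the spectrum of $T$ on $\ell^2(\Z^m)$ lies in $(0,\infty)$. Then the solutions of $T\psi=0$ with
\begin{equation}\label{slow}
\sum_k(1+Q(k))|\psi(k)|^2\me^{-\delta|k_m|}<\infty
\end{equation}
form a space of dimension at most two.
\end{Lemma}

\begin{proof}
The proof is an energy estimate of Saint-Venant type. We take $\delta\le1$, and constants depend only on $v$ and $B$. Call $\{k:k_m=n\}$ the $n$th row, and choose in it a point $o_n$ with $Q(o_n)\le\pi^2$. In case (Z) each row is a single point.

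The support of $v$ is symmetric and generates $\Z^m$. So $o_n$ can be joined to $o_{n+1}$ by a path of bounded length with steps in $\operatorname{supp}v$. It can also be joined to each point of its row with $Q\le M$ by such a path, of length at most $C_M$.

\emph{Step 1: a positive solution.} The function $\varphi=T^{-1}\delta_{o_N}$ is positive and bounded, and $v(k-l)\varphi(l)\le(E+Q(k))\varphi(k)$. Along the paths above this gives
\begin{equation}\label{harnack}
\varphi(o_{n\pm1})\le C_1\varphi(o_n),\qquad
C_M^{-1}\le\varphi(k)/\varphi(o_{k_m})\le C_M\ \text{ if }Q(k)\le M .
\end{equation}
Let $R=\max\{|l_m|:v(l)>0\}$, and fix $M>\pi^2$ with $M-B\ge2\|v\|_1C_1^R$. If $Q(k)>M$, the equation gives
\begin{equation}\label{tail}
\varphi(k)\le\frac{\|v\|_1}{Q(k)-B}\max_{v(k-l)>0}\varphi(l).
\end{equation}
Move from $k$ to a maximizing neighbor and repeat. At each step $\varphi$ is multiplied by at least $2C_1^R$, so the ratio $\varphi(k)/\varphi(o_{k_m})$ increases. Since $\varphi$ is bounded, we reach $\{Q\le M\}$. Hence the ratio is at most $C_M$ everywhere. A second use of \eqref{tail} gives $\varphi(k)\le C\varphi(o_{k_m})/(1+Q(k))$.

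Normalize $\varphi(o_0)=1$ and let $N\to\infty$ along a subsequence. We obtain a positive solution of $T\varphi=0$ that satisfies \eqref{harnack} and
\begin{equation}\label{row}
\sum_{k_m=n}(1+Q(k))\varphi(k)^2\le C\varphi(o_n)^2 .
\end{equation}

\emph{Step 2: the flux.} Let $\psi$ be a real solution satisfying \eqref{slow}. Put
\[
f=\psi/\varphi,\qquad\gamma_{kl}=v(k-l)\varphi(k)\varphi(l),\qquad J_{kl}=\gamma_{kl}(f(l)-f(k)).
\]
Then $\sum_l\gamma_{kl}=(E+Q(k))\varphi(k)^2$ and $\sum_lJ_{kl}=0$. The flux $\sum_{k_m\le n<l_m}J_{kl}$ converges absolutely and does not depend on $n$. It is a linear functional of $\psi$. So it suffices to prove that $f$ is constant when the flux is zero.

\emph{Step 3: a Poincar\'e inequality.} Put $\eta_n=\me^{-\delta|n|}$, $\eta(k)=\eta_{k_m}$, and
\[
g(k)=f(k)-f(o_{k_m}),\qquad d_n=f(o_{n+1})-f(o_n).
\]
Let $d_{kl}$ be the sum of $|d_n|$ over $\min(k_m,l_m)\le n<\max(k_m,l_m)$. By \eqref{slow} and \eqref{row}, the quantities
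\[
\cD=\sum_{k,l}\eta(k)\gamma_{kl}(f(l)-f(k))^2,\qquad
\cN=\sum_k\eta(1+Q)\varphi^2g^2
\]
are finite. On the paths starting at $o_n$, the weights $\gamma_{kl}$ are comparable to $\varphi(o_n)^2$, and each edge lies on a bounded number of paths. Together with \eqref{row}, this gives
\begin{equation}\label{paths}
\sum_{k,l}\eta(k)\gamma_{kl}d_{kl}^2\le C\sum_n\eta_n\varphi(o_n)^2d_n^2\le C\cD,\qquad
\sum_{Q\le M'}\eta\varphi^2g^2\le C\cD,
\end{equation}
where $M'=2(B+\|v\|_1)+1$.

Let $\chi=\sqrt\eta\,\varphi g$. The ground state identity and the bound $|g(l)-g(k)|\le|f(l)-f(k)|+d_{kl}$ give
\[
(\chi,T\chi)=\frac12\sum_{k,l}\gamma_{kl}\big((\sqrt\eta g)(l)-(\sqrt\eta g)(k)\big)^2\le C\cD+C\delta^2\cN .
\]
On the other hand, by the second part of \eqref{paths},
\[
(\chi,T\chi)\ge\sum(Q-B-\|v\|_1)\chi^2\ge\tfrac12\cN-C\cD .
\]
For small $\delta$ we conclude that $\cN\le C\cD$.

\emph{Step 4: conclusion.} Assume that the flux is zero. Choose $F_n$ with $F_{n+1}-F_n=\eta_nd_n$, and put $\Theta(k)=\eta(k)g(k)+F_{k_m}$. Then
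\[
\sum_{k,l}J_{kl}(\Theta(l)-\Theta(k))=0 .
\]
Indeed, the part coming from $\eta g$ vanishes because $\sum_lJ_{kl}=0$, and the part coming from $F$ vanishes because the flux does. All sums converge absolutely by Step 3. When $\gamma_{kl}>0$,
\[
\Theta(l)-\Theta(k)=\eta(k)(f(l)-f(k))+O(\delta)\,\eta(k)(|g(l)|+d_{kl}).
\]
The Cauchy--Schwarz inequality and Step 3 now give $\cD\le C\delta\cD$. So $\cD=0$ for small $\delta$, and $f$ is constant.
\end{proof}

\begin{Proposition}\label{accel}
For every $\kappa>0$, the acceleration at $\lambda_1$ is $0$ or $1$.
\end{Proposition}

\begin{proof}
Suppose that the acceleration is $j\ge1$. Take $\delta$ from Lemma \ref{liouville} with $B=|\lambda_1|+|\alpha|+1$. For a small $y\in(0,\delta/2)$, the cocycle is uniformly hyperbolic at height $y$, and its multiplier has winding number $-j$. This remains true for an energy $E$ slightly above $\lambda_1$ and a reduced fraction $\beta=p/q$ close to $\alpha$.

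The supremum over $\theta$ of the top of the spectrum is continuous in the frequency. Indeed, by a partition of unity it is within $O(N^{-2})$ of the largest Dirichlet eigenvalue over all phases and all intervals of length $N$. So we may assume that $E$ exceeds this supremum at frequency $\beta$. For any $\xi$, the operator $T$ is a direct integral of Floquet restrictions of $E-\cL$ at real phases. Hence it satisfies the hypothesis of Lemma \ref{liouville}.

At frequency $\beta$, the function $D(\theta)=\operatorname{tr}A_q(\theta)$ is entire, $1/q$-periodic, and real on $\R$. At height $y$ we have $D=Z+Z^{-1}$, where $|Z|>1$ and $Z$ is a product of $q$ translates of the multiplier. So $D-2\cos2\pi q\xi$ has winding number $-jq$ at height $y$, and $jq$ at height $-y$. It therefore has $2j$ zeros modulo $1/q$ between these heights. We choose $\xi$ so that they are simple.

At each such zero $\theta$ there is a nonzero Floquet solution
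\[
u(x)=\me^{2\pi\mi\xi x}\sum_n\tilde u(n)\me^{2\pi\mi nx/q},
\]
with $n\in\Z/q\Z$ in case (Z) and $n\in\Z$ in case (R). Comparing Fourier coefficients shows that
\[
\psi(k)=\tilde u(q\,\omega(k))\,\me^{-2\pi\mi\theta k_m}
\]
is a nonzero solution of $T\psi=0$. It satisfies \eqref{slow}, since $u$ is smooth in case (R) and $2y<\delta$. Translation by $q$ in case (Z), or by $(-p,q)$ in case (R), multiplies $\psi$ by $\me^{-2\pi\mi q\theta}$. These $2j$ numbers are distinct, so the solutions are independent. By Lemma \ref{liouville}, $2j\le2$.
\end{proof}

\subsection{The critical coupling}
\begin{Proposition}\label{transversal}
If $\lambda_1$ is critical at the coupling $\kappa_0$, then $\underline L(\kappa)/(\kappa-\kappa_0)$ has a limit in $(0,\infty)$ as $\kappa\searrow\kappa_0$.
\end{Proposition}

\begin{proof}
The acceleration vanishes at $\kappa=0$, so $\kappa_0>0$. By Proposition \ref{accel}, at $\kappa_0$ we have $L(\lambda_1,y)=y$ on some interval $[0,2y_*]$. For $(E,\kappa)$ near $(\lambda_1(\kappa_0),\kappa_0)$, the cocycle is uniformly hyperbolic at height $y_*$ with slope one. So
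\[
\ell(E,\kappa)=L(E,y_*)-y_*
\]
is real analytic there. On $[0,y_*]$ the convex function $L(E,\cdot)$ has only the slopes $0$ and $1$. Hence
\begin{equation}\label{identity}
L(E)-h(E)=\ell(E,\kappa).
\end{equation}
In particular $h$ is continuous near this point.

Put $f(s,\kappa)=\ell(\lambda_1(\kappa)+s,\kappa)$, so that $f(0,\kappa_0)=0$. Let $s>0$ and $\kappa-\kappa_0>0$ be small, and put $s'=s\kappa_0/\kappa$. By \eqref{identity}, Lemma \ref{mono} and the continuity of $h$,
\[
f(s,\kappa)\ge L_{\kappa_0}(s)-h_{\kappa_0}(s')=L_{\kappa_0}(s)-L_{\kappa_0}(s')+f(s',\kappa_0).
\]
Since $L_{\kappa_0}$ is concave and $\partial_sf$ is bounded,
\[
f(s,\kappa)-f(s,\kappa_0)\ge\big(L_{\kappa_0}'(s)-C\big)\,s\,(\kappa-\kappa_0)/\kappa .
\]
Since $\partial_sf$ is Lipschitz in $\kappa$, the left side differs from $f(0,\kappa)$ by at most $Cs(\kappa-\kappa_0)$. Therefore
\begin{equation}\label{gain}
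f(0,\kappa)\ge\big(L_{\kappa_0}'(s)-C'\big)\,s\,(\kappa-\kappa_0)/\kappa ,
\end{equation}
with $C'$ independent of $s$ and $\kappa$.

Now $L_{\kappa_0}(0)=0$, while $L_{\kappa_0}(s)\ge L_0(s)\ge\sqrt s/2$ for small $s$. By concavity, $L'_{\kappa_0}(s)\to\infty$ as $s\searrow0$. Fixing a small $s$ in \eqref{gain}, we get $f(0,\kappa)\ge a(\kappa-\kappa_0)$ for some $a>0$.

By \eqref{identity}, $\underline L(\kappa)>0$. Since $\lambda_1$ lies in the spectrum, Theorem \ref{known}(3) and (4) force $h_\kappa(0)=0$. Thus $\underline L(\kappa)=\ell(\lambda_1(\kappa),\kappa)$. This has a finite right derivative at $\kappa_0$ because $\lambda_1$ is convex, and the derivative is at least $a$.
\end{proof}

\begin{Lemma}\label{large}
For every irrational $\alpha$, $\underline L(\kappa)>0$ when $\kappa$ is large.
\end{Lemma}

\begin{proof}
In case (Z) this is Herman's bound \cite{H}. In case (R), keep two linearly independent modes of $V$ and rescale $x$. By Theorem \ref{main2}(1), it suffices to treat $H+W$ for large $K$, where
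\[
H=\partial_x^2+K\cos2\pi x,\qquad W(x)=\cos2\pi(\theta+\alpha'x),\qquad\alpha'\notin\mathbb Q .
\]
Let $\mu$ be the top of the spectrum of $H$. Then $\lambda_1=\mu+r$ with $|r|\le1$.

Let $H_J$ be the restriction of $H$ to $J=[-\frac12,\frac12]$, with a Dirichlet or Neumann condition at each end. As $K\to\infty$, the harmonic approximation \cite{S} shows that its top eigenvalue is $\mu+o(1)$, with an eigenfunction concentrating at $0$. For $j\ge2$ its $j$th eigenvalue is at most $\mu-C^{-1}\max(\sqrt K,j^2)$. So $(\mu+1-H_J)^{-1}$ differs from the top eigenprojection by $o(1)$ in trace norm.

The four entries of the transfer matrix across $J$ are the characteristic functions of these four boundary problems. By the Gelfand--Yaglom formula, the ratio of an entry for $H+W$ at energy $\mu+r$ to the same entry for $H$ at energy $\mu+1$ is
\begin{equation}\label{ratio}
\det\big(1+(r-1-W)(\mu+1-H_J)^{-1}\big)=r-W(0)+o(1),
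\end{equation}
uniformly for $\theta$ in a fixed strip.

By evenness, the matrix for $H$ at $\mu+1$ has the form $\left(\begin{smallmatrix}a&b\\b'&a\end{smallmatrix}\right)$, with positive entries and $bb'=a^2-1$. At energy $\mu$ its diagonal entries equal $1$, so \eqref{ratio} with $W=0$ and $r=0$ shows that $a\to\infty$. After a constant diagonal conjugation, the cocycle of $H+W$ at $\lambda_1$ is therefore
\[
a\left[(r-\cos2\pi\theta)\begin{pmatrix}1&1\\1&1\end{pmatrix}+o(1)\right].
\]
By Theorem \ref{known}(1), $\underline L=\log a+O(1)\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(1) and (2)]
The function $\underline L$ is continuous and nondecreasing, vanishes at $0$, and is eventually positive. So its zero set is an interval $[0,\kappa_c]$ with $\kappa_c<\infty$.

If the acceleration at $\lambda_1$ vanished for $\kappa=\kappa_c$, it would vanish for slightly larger $\kappa$. There $\underline L>0$, so $\lambda_1$ would lie outside the spectrum by Theorem \ref{known}(3) and (4). Hence $\lambda_1$ is critical at $\kappa_c$, and $\kappa_c>0$. Proposition \ref{transversal} gives the asymptotics at $\kappa_c$. It also shows that no $\kappa_0<\kappa_c$ is critical.
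\end{proof}

\subsection{Extended and localized ground states}
\begin{proof}[Proof of Theorem \ref{main1}(3)]
\textbf{Case 1: $\kappa<\kappa_c$.} The rotation number at $\lambda_1$ is zero, so Theorem \ref{reduce} applies. Since $\underline L=0$, the constant matrix has an eigenvalue of modulus one. Its eigenvector gives a nonzero almost periodic solution of $\cL\psi=\lambda_1\psi$, which we may take real. It changes sign at most once, so by recurrence we may assume $\psi\ge0$.

If $\inf\psi=0$, some uniform limit of translates of $\psi$ is a nonnegative solution with a zero. That limit vanishes identically, which is impossible. So $\psi$ lies between two positive constants, and Theorem \ref{main2}(2) with $c^\sharp=c$ and $p=0$ gives $\phi$.

\smallskip
\textbf{Case 2: $\kappa>\kappa_c$.} Write $L=\underline L>0$ and take $\theta=0$. For $E>\lambda_1$, the function $R_E=\int_0^\infty\me^{-Et}\me^{t\cL}1\,dt$ is positive definite by Proposition \ref{ginibre}. With the Schur test this gives $R_E(0)=\sup R_E\ge(E-\lambda_1)^{-1}$. So a limit of $R_E/R_E(0)$ as $E\searrow\lambda_1$ is a solution of $\cL\psi=\lambda_1\psi$ with $0<\psi\le\psi(0)=1$.

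We claim that $\psi(x)\le\me^{-L|x|/10}$ for all integers $x$ with $|x|$ large. By Harnack's inequality this proves the theorem.

Let $F_N(\theta)$ be the value at $N$ of the solution with phase $\theta$, energy $\lambda_1$, $u(0)=0$, and $u(1)=1$ in case (Z) or $u'(0)=1$ in case (R). For real $\theta$ it is positive. Harnack's inequality at both ends of $[0,N]$ gives $\|A_N\|\le CF_N$ for large $N$, so
\begin{equation}\label{lower}
\max_\T F_N\ge C^{-1}\me^{NL}.
\end{equation}
By Proposition \ref{accel}, Theorem \ref{known}(5) and the three lines theorem, there is $y_*>0$ such that
\begin{equation}\label{upper}
|F_N|\le\me^{N(L+|y|)+o(N)}\quad\text{at all heights }|y|\le y_* .
\end{equation}
For integers $a<n<a+N$ we have the Poisson formula
\begin{equation}\label{poisson}
F_N(a\alpha)\psi(n)=F_{a+N-n}(n\alpha)\psi(a)+F_{n-a}(a\alpha)\psi(a+N).
\end{equation}

Suppose that the claim fails at $x$, and put $N=|x|$. Let $\mathcal I$ be the set of integers in $[-0.8N,-0.2N]\cup[x-0.8N,x-0.2N]$. It has $1.2N+O(1)$ elements. For $a\in\mathcal I$, formula \eqref{poisson} with $n=0$ or $n=x$ gives
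\[
F_N(a\alpha)\le\me^{0.9NL+o(N)}.
\]
By \eqref{upper} and Cauchy's estimate, $|F_N''|\le\me^{NL+o(N)}$ on $\R$. Since $F_N\ge0$ there, we have $|F_N'|^2\le2F_N\sup|F_N''|$. Hence $|F_N'(a\alpha)|\le\me^{0.95NL+o(N)}$.

Let $S(\zeta)=\prod_{a\in\mathcal I}(2\sin\pi(\zeta-a\alpha))^2$, and let $S_a$ be the product without the factor $a$. Since $\alpha$ is Diophantine, the nodes $a\alpha$ are $N^{-C}$-separated and have discrepancy $O(N^{-\sigma})$ for some $\sigma>0$. The mean of $\log|2\sin\pi\zeta|^2$ at height $y$ is $|y|$. Koksma's inequality, applied to the logarithm truncated at level $-C\log N$, therefore gives
\[
\max_\T S_a\le\me^{o(N)},\qquad S_a(a\alpha)\ge\me^{-o(N)},
\]
and $|S|=\me^{1.2Ny_*+o(N)}$ at heights $\pm y_*$. The separation also gives $|S_a'/S_a|\le N^C$ at $a\alpha$.

For real $\theta$ other than a node, apply the residue theorem to
\[
\zeta\mapsto S(\theta)\,\pi\cot\pi(\zeta-\theta)\,F_N(\zeta)/S(\zeta)
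\]
between the heights $\pm y_*$. The residue at $\theta$ is $F_N(\theta)$. The residue at a node $a\alpha$ is at most $\me^{0.95NL+o(N)}$ in modulus, because the double zero of $S(\theta)$ absorbs the cotangent and its derivative. Bounding the boundary integrals by \eqref{upper}, we find
\[
F_N(\theta)\le\me^{0.95NL+o(N)}+\me^{NL-0.2Ny_*+o(N)} .
\]
For large $N$ this contradicts \eqref{lower}.
\end{proof}

\subsection{Proof of the applications}\label{apps}
\begin{proof}[Proof of Corollary \ref{cor1}]
Every speed in $[w^*,\underline w)$ is attained, by \cite[Theorem 1.5]{NR} and \cite[Theorem 1.1]{LWZZ}. No speed above $\underline w$ is attained, by \cite[Theorem 2.2]{LXZZ}. Both assertions now follow from Theorem \ref{main1}(1), since $w^*$ stays bounded and $\lambda_1$ has a positive limit as $\kappa\searrow\kappa_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We check the hypothesis of Theorem \ref{main2}(2) with $I=\{1\}$.

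In (1), take $c^\sharp=2|\kappa|\cos2\pi\theta$. For $V=2\cos2\pi\theta$ one has $\underline L(\kappa)=\max(0,\log\kappa)$ by \cite{BJ}. So $\kappa_c=1$, and Theorem \ref{main1}(3) supplies the eigenfunction. If $|\kappa|>1$ and $\alpha_2=\dots=\alpha_d=0$, a planar front with direction $e_1$ is a one-dimensional transition front. Its speed is bounded by Corollary \ref{cor1}, so the bound $1$ cannot be increased.

In (2), take $c^\sharp=\sum_{k\ne0}|\hat c(k)|\me^{2\pi\mi k\cdot\theta}$, which is small in $C^r$. For large $r$ and small $\epsilon$, the operator $\Delta_1+c^\sharp$ has a positive quasi-periodic eigenfunction, by \cite[Section 5.3]{LWZZ} on $\Z$ and by \cite{Ko} on $\R$.
\end{proof}

\end{document}
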